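\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\mult}{mult}

\title{On the Noether inequality for algebraic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

J.~A.~Chen, M.~Chen and C.~Jiang \cite{CCJ, Add} established the optimal inequality $\vol\geq \frac43p_g-\frac{10}3$ for $3$-folds of general type with $p_g\leq4$ or $p_g\geq 11$, and Chen, Hu and Jiang \cite{CHJ} settled the remaining genera. Question 1.7 of \cite{CCJ} asks for the Noether inequality in higher dimensions. Some inequality $\vol\geq a_np_g-b_n$ with $a_n>0$ holds in each dimension $n$ \cite[Corollary 5.1]{CJ}, but to our knowledge no explicit one was available for $4$-folds. The product construction of \cite[Section 4]{ETW}, applied to $X_{28}\subset\bP(1,3,4,5,14)$, gives $a_4\leq\frac4{15}$.

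This paper proves an explicit inequality for all $4$-folds, and finds the optimal one apart from a single case which is not known to occur. Call a smooth projective $3$-fold $F$ of general type \emph{exceptional} if $p_g(F)=1$, $h^{2,0}(F)>0$, $\vol(F)<\frac1{12}$, and the pair formed by its canonical model and its effective canonical divisor is not lc.

\begin{thm}\label{main}
Let $X$ be a projective $4$-fold of general type.
\begin{enumerate}
\item One has $\vol(X)\geq\frac1{30}(p_g(X)-7)$.
\item Assume that $p_g(X)\geq138$ and that $|K_X|$ is not composed with a pencil of exceptional $3$-folds. Then
\begin{equation}\label{N}
\vol(X)\geq\frac{3113}{38700}\,(p_g(X)+1)-\frac4{15}.
\end{equation}
If equality holds, then $|K_X|$ is composed with a rational pencil of $3$-folds whose canonical models are hypersurfaces $X_{28}\subset\bP(1,3,4,5,14)$.
\item For every integer $k\geq1$ there is a minimal $4$-fold of general type with $p_g=43k-1$ for which \eqref{N} is an equality.
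\end{enumerate}
\end{thm}

We have not been able to remove the second assumption in (2). We know of no $3$-fold satisfying even the first three conditions in the definition of an exceptional $3$-fold. Without that assumption, the theorem places the optimal slope in dimension $4$ between $\frac1{30}$ and $\frac{3113}{38700}\approx0.0804$.

The ground field is $\bC$, and the terminology is that of \cite{KM}. Minimal models are $\bQ$-factorial and terminal, and $P_m$ denotes the $m$-th plurigenus. A property of the members of a canonical pencil refers to the very general fiber of the induced fibration. We use the following facts about a $3$-fold $F$ of general type.
\begin{itemize}
\item If $p_g(F)\geq2$, then $\vol(F)\geq\frac13$ \cite{Ch}. If $q(F)>0$, then $\vol(F)\geq\frac38$ \cite[Theorem 1.5]{Ji}.
\item If $p_g(F)>0$, then $\vol(F)\geq\frac1{30}$. In case of equality the canonical ring is $\bC[x,y,z,t,w]/(w^2-G(x,y,z,t))$, with weights $1,3,4,5,14$. This is a recent theorem of Bie, Du and Yu \cite[Theorems 1.1 and 1.2]{BDY}. The bound for $\chi(\cO_F)\leq0$ goes back to \cite{CC08}.
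\end{itemize}

In \cite{Add}, a log canonical threshold of the fiber controls the base locus of the canonical pencil. Here a refinement of the threshold controls the volume itself. Let $F_0$ be a canonical model of dimension $n-1$ and volume $V$, and let $D\in|K_{F_0}|$. Denote by $A(v)$ the log discrepancy of a divisorial valuation $v$ with respect to $F_0$. Regarding sections as rational functions, put for $0\leq s\leq1$
$$
R^s_m=\{h\in H^0(F_0,mD)\mid -v(h)\leq ms\,(A(v)+v(D))\text{ for all }v\},
$$
$$
\psi(s)=\limsup_{m\to\infty}\frac{\dim R^s_m}{m^{n-1}/(n-1)!},\qquad \nu(F_0,D)=n\int_0^1\psi(s)\,ds.
$$
Clearly $\psi\leq V$. If $(F_0,cD)$ is lc for some $c\geq0$, then $H^0(kD)\subset R_m^s$ whenever $k\leq m\min\{1,(1+c)s\}$. Integration gives
\begin{equation}\label{nulct}
\nu(F_0,D)\geq\frac{1+nc}{1+c}\,V.
\end{equation}

\begin{prop}\label{slope}
Let $X$ be a projective $n$-fold of general type such that $|K_X|$ is composed with a pencil. Let $F_0$ be the canonical model of a very general fiber, $V$ its volume, and $D\in|K_{F_0}|$ the divisor induced by $|K_X|$. Then
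$$\vol(X)\geq\nu(F_0,D)\,(p_g(X)+1)-2nV,$$
with strict inequality if the pencil is irrational.
\end{prop}

To apply this for $n=4$, one has to understand the $3$-folds of volume less than $\frac1{12}$.

\begin{prop}\label{gap}
Let $F$ be a $3$-fold of general type with $p_g(F)>0$, $h^{2,0}(F)=0$ and $\vol(F)<\frac1{12}$. Then $q(F)=0$, $p_g(F)=P_2(F)=1$, and the volume and the basket of a minimal model are one of
$$
\tfrac1{30},\ \{(1,2),(1,3),(1,5)\};\qquad \tfrac1{20},\ \{(1,4),(2,5)\};\qquad \tfrac1{14},\ \{(1,2),(2,7)\}.
$$
\end{prop}

Here $(b,r)$ stands for $\frac1r(1,-1,b)$. The three cases are realized by $X_{28}$, $X_{21}\subset\bP(1,3,4,5,7)$ and $X_{12,15}\subset\bP(1,3,4,5,6,7)$ \cite{IF}.

\begin{prop}\label{three}
Let $F$ be as in Proposition \ref{gap}, with canonical model $F_0$, and let $D$ be the unique member of $|K_{F_0}|$.
\begin{enumerate}
\item If $\vol(F)=\frac1{14}$, then $\lct(F_0;D)\geq\frac18$.
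\item If $\vol(F)=\frac1{20}$, then $\lct(F_0;D)\geq\frac4{15}$.
\item If $\vol(F)=\frac1{30}$, then $\nu(F_0,D)\geq\frac{3113}{38700}$.
\end{enumerate}
\end{prop}

The constant in (3) comes from the singularity $w^2=z^7+t^5$, which $D$ may acquire at the point of index $3$. We first deduce the theorem from the three propositions.

\begin{proof}[Proof of Theorem \ref{main}]
For (1) and (2) we may assume that $p_g=p_g(X)\geq8$, that $X$ is smooth and dominates its canonical model, and that $\Mov|K_X|$ is free. Let $L$ be the pullback of the canonical class of the canonical model.

Suppose that the canonical image has dimension at least $2$. A general $S\in\Mov|K_X|$ is then a smooth irreducible $3$-fold of general type, and $p_g(S)\geq h^0(2S|_S)\geq 2p_g-3$. By Kawamata's extension theorem \cite[Theorem A]{Kaw}, the map $H^0(m(K_X+S))\to H^0(mK_S)$ is surjective for $m\geq2$. Multiplication by a power of the fixed part of $|K_X|$ embeds its source in $H^0(2mK_X)$. Hence $\vol(S)\leq(2L|_S)^3\leq8L^4$. By \cite{Add} we get $\vol(X)\geq\frac13p_g-\frac{11}{12}$, which is strictly stronger than (1) and \eqref{N}.

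Now suppose that $|K_X|$ is composed with a pencil, with very general fiber $F$. Put $\ell=p_g+1$ and $V=\vol(F)$. Since $p_g(F)>0$, we have $V\geq\frac1{30}$. Proposition \ref{slope} and \eqref{nulct} with $c=0$ give $\vol(X)\geq V(\ell-8)$, which proves (1). If $F$ is not exceptional, then by Proposition \ref{gap} it falls into one of the columns below. The bounds follow from \eqref{nulct} and Propositions \ref{slope} and \ref{three}.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c}
 & V\geq\frac1{12} & (F_0,D)\text{ lc} & V=\frac1{14} & V=\frac1{20} & V=\frac1{30}\\ \hline
\vol(X)\geq & \frac{\ell}{12}-\frac23 & \frac\ell{12}-\frac4{15} & \frac{2\ell}{21}-\frac47 & \frac{31\ell}{380}-\frac25 & \frac{3113\ell}{38700}-\frac4{15}
\end{array}
$$
For $\ell\geq139$ the last bound is strictly the smallest. This proves (2).

For (3) we use a hypersurface in a weighted projective bundle, as is done for $3$-folds in \cite{CP}. Let $\bP\to\bP^1$ be the relative Proj of the symmetric algebra of
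$$\cO(43k)x\oplus\cO(59k)y\oplus\cO(82k)z\oplus\cO(103k)t\oplus\cO(287k)w,$$
where $x,y,z,t,w$ have weights $1,3,4,5,14$. Choose $\alpha\in H^0(\cO(630k))$ with simple zeros. The equation
$$w^2=z^7+t^5y+y^9x+\alpha x^{28}$$
is a map from $\cO(574k)$ to the part of weight $28$. Let $X\subset\bP$ be its zero locus, and $F$ a fiber of $X\to\bP^1$.

At a singular point of the relative affine cone one has
$$w=z=t^4y=t^5+9y^8x=y^9+28\alpha x^{27}=\alpha'x^{28}=0,$$
which forces all five coordinates to vanish. So $X$ is quasi-smooth. Its singular locus consists of three disjoint sections, of transverse types $\frac12(1,1,1)$, $\frac13(1,2,2)$ and $\frac15(1,4,4)$. Thus $X$ is $\bQ$-factorial and terminal.

Since $43+59+82+103+287=574$, adjunction gives $K_X=\cO_X(1)-2F$. This class is ample, and $p_g(X)=43k-1$. As $X$ is a double cover of a $\bP(1,3,4,5)$-bundle,
$$K_X^4=\frac2{60}\Big(43+\frac{59}3+\frac{82}4+\frac{103}5\Big)k-\frac8{30}=\frac{3113}{38700}\cdot43k-\frac4{15}.\qedhere$$
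\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
We bound Harder--Narasimhan slopes, in the tradition of Xiao \cite{Xi}, by means of twisted weak positivity. We may assume that $X$ is smooth and that there is a fibration $f\colon X\to B$ onto a curve of genus $g$ with
$$|K_X|=f^*|M|+\sum d_iD_i,$$
where $\sum D_i$ has simple normal crossings. The degree $a$ of $M$ equals $p_g(X)-1$ if $g=0$, and is at least $p_g(X)$ otherwise.

For rational $0<s<1$, put $\Delta_s=\sum\min\{1,\frac{1-s}sd_i\}D_i$. The pair $(X,\Delta_s)$ is lc. Hence for sufficiently divisible $m$ the bundle
$$\mathcal E_m^s=f_*\cO_X\big(ms(K_{X/B}+\Delta_s)\big)$$
is nef (\cite[Theorem 4.13]{Cam}, \cite[Theorem 1.1]{Fu}). On a very general fiber $F$ we have
$$s(K_X+\Delta_s)|_F\sim_\bQ\sum\min\{s(d_i+1),d_i\}D_i|_F.$$
For the valuation $v$ of a component of $D_i|_F$ one has $d_i+1=A(v)+v(D)$ and $d_i\geq v(D)$. So the volume of this divisor is at least $\psi(s)$, and
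$$\operatorname{rank}\mathcal E_m^s\geq\frac{\psi(s)}{(n-1)!}m^{n-1}-o(m^{n-1}).$$

Since $s\Delta_s\leq(1-s)\sum d_iD_i$, there is an injection
$$\mathcal E_m^s\otimes\cO_B\big(msK_B+m(1-s)M\big)\hookrightarrow f_*\cO_X(mK_X).$$
Let $\mu_j$ be the Harder--Narasimhan slopes of the right-hand side, counted with multiplicity. At least $\operatorname{rank}\mathcal E_m^s$ of them satisfy
$$\mu_j\geq m\big(s(2g-2)+(1-s)a\big).$$
By Riemann--Roch, $h^0(mK_X)\geq\sum_j\max\{\mu_j,0\}-O(m^{n-1})$. Apply this to finitely many values of $s$ at once, let $m\to\infty$, and then refine the set of values.

If $g=0$, put $\ell=a+2=p_g(X)+1$. The slope bound is $m(a-s\ell)$, and we obtain
$$\vol(X)\geq n\ell\int_0^{1-2/\ell}\psi(s)\,ds\geq\nu(F_0,D)\,\ell-2nV.$$
If $g>0$, the slope bound is at least $m(1-s)a$, so $\vol(X)\geq\nu(F_0,D)\,p_g(X)$. This is strictly stronger than required, because $\nu(F_0,D)\leq nV$.
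\end{proof}

For the remaining proofs, let $Y$ be a minimal model of a $3$-fold $F$ as in Proposition \ref{gap}. Write $K$ for the canonical class of $Y$ or $F_0$, and $V=K^3$. By the facts recalled above, $p_g=1$ and $q=0$, so $\chi(\cO_Y)=0$. Reid's formula \cite[Section 10]{Re} reads, for $m\geq2$,
\begin{equation}\label{RR}
P_m=\sum_{j=1}^{m-1}\Big(\frac{j^2}2V+\sum_{(b,r)}r\,\phi\Big(\frac{jb}r\Big)\Big),\qquad\phi(u)=\frac{\{u\}(1-\{u\})}2,
\end{equation}
where $(b,r)$ runs over the basket and $0<b\leq r/2$. Let $T$ be a Weil divisor on $Y$, locally of type $iK$ at the basket point $(b,r)$, where $i$ depends on the point. Then
\begin{equation}\label{cong}
KT^2\equiv\sum\Big(\frac{b^2i^2}r-bi\Big)\pmod 2,\qquad K^2T\equiv\sum\frac{b^2i}r\pmod1.
\end{equation}
The first congruence is obtained by adding Reid's formulas for $\chi(T)$ and $\chi(-T)$. The second follows by applying the first to $T+K$; see \cite[(2.3)]{BDY2}.

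\begin{proof}[Proof of Proposition \ref{gap}]
Let $W\to Y$ be a sufficiently high resolution and $L$ the pullback of $K$. Every pencil induces a fibration $f\colon W\to\bP^1$. Let $S$ be a general fiber and $H=L|_S$, and suppose that $L-\mu S$ is $\bQ$-effective with $\mu>0$. We use three standard estimates.
\begin{enumerate}
\item[(a)] $V\geq\mu H^2\geq\mu^3/(1+\mu)^2$; see \cite[Corollary 2.3]{CCJ}.
\item[(b)] Let $C$ be a general fiber of a fibration on $S$, with $H-\beta C$ numerically equivalent to an effective $\bQ$-divisor and $\beta>0$. Put $\xi=H\cdot C$. Then $H^2\geq\beta\xi$, and
$$m\xi\geq2+\lceil(m-1-\mu^{-1}-\beta^{-1})\xi\rceil$$
for every integer $m$ for which the number being rounded exceeds $1$; see \cite[Section 2]{CC10} or \cite[(2.4)]{BDY}. In particular $\xi\geq2/(1+\mu^{-1}+\beta^{-1})$.
\item[(c)] Consider a space of sections with moving part $N$ such that $mL-N$ is $\bQ$-effective, and whose restriction to $S$ has dimension $\rho\geq2$. Either the restriction is composed with a pencil, and (b) applies with $\beta=(\rho-1)/m$, or it is generically finite and $m^2H^2\geq (N|_S)^2\geq2\rho-4$. The last inequality holds because $S$ is not ruled \cite[Section 1]{Be}.
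\end{enumerate}
By (a) and $V<\frac1{12}$, we always have $\mu<\frac23$. Write the globally generated part of $f_*\cO_W(mK_W)$ as $\bigoplus_{i=1}^{\rho_m}\cO(a_i)$. Then $\rho_m$ is the dimension of the restriction of $H^0(mK)$ to $S$, and
\begin{equation}\label{split}
P_m=\sum_i(a_i+1),\qquad 0\leq a_i<\tfrac23m.
\end{equation}

\begin{claim}
$P_2=1$.
\end{claim}

\begin{proof}
On $[0,\frac12]$ one has $\phi(3u)+\phi(2u)\geq\phi(u)$. So \eqref{RR} gives $P_3>P_2$ and $P_4\geq2P_2+6V$. Suppose that $P_2\geq2$, so that $P_3\geq3$ and $P_4\geq5$. Take a pencil in $|2K|$, with $\mu=\frac12$. Then $H^2<\frac16$ by (a).

By \eqref{split}, $\rho_3\geq2$. This gives a curve $C$ as in (b) with $\beta=\frac13$. Hence $\xi\geq\frac13$, and taking $m=10$ in (b) gives $\xi\geq\frac25$. On the other hand $\xi\leq3H^2<\frac12$. Since $4\xi<2$ and $C$ is not rational, the $4$-canonical map contracts $C$.

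If $\rho_4\geq3$, then $H^2\geq\frac12\xi>\frac16$, which is absurd. So $\rho_4=2$, and both $a_i$ are positive by \eqref{split}. The moving part $N$ of $|4K_W-S|$ then satisfies $L\cdot N\cdot S\geq\xi$. Therefore
$$4V\geq L^2S+L^2N\geq H^2+\tfrac12L\cdot N\cdot S\geq\tfrac56\xi\geq\tfrac13,$$
a contradiction.
\end{proof}

Put $\sigma=\sum b$ and $\sigma'=\sum b^2/r\leq\sigma/2$. Now \eqref{RR} gives $V=2-\sigma+\sigma'$, so $\sigma\in\{2,3\}$.

Suppose that $\sigma=2$. Then $\sigma'<\frac1{12}$, and \eqref{RR} gives $P_3=3$ and $P_5=10$. A pencil in $|3K|$ has $\rho_3\geq2$ by \eqref{split}. So the $3$-canonical image is a surface, and its fibers $C$ satisfy $\xi\geq\frac27$ by (b). Let $N=\Mov|5K_W|$. If $N$ is big, then $125V\geq N^3\geq2\cdot9-4$, by the inequality in (c) applied on a general member of $|N|$. Otherwise $N^2\equiv eC$ with $e\geq P_5-2$, and $25V\geq8\xi\geq\frac{16}7$. Both contradict $V<\frac1{12}$.

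Thus $\sigma=3$ and $1<\sigma'<\frac{13}{12}$. The solutions are the three baskets in the statement and $\{(1,2),(1,2),(1,r)\}$ with $r\geq13$. It remains to exclude the latter, for which
$$V=\frac1r\leq\frac1{13},\qquad P_3=2,\quad P_4=4,\quad P_5=6,\quad P_7=12.$$
Take the pencil $|3K|$, with $\mu=\frac13$. In (b) we then have $H^2\geq2\beta^2/(4\beta+1)$. Together with (c), this gives
\begin{equation}\label{tab}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
(m,\rho)&(5,5)&(5,4)&(7,7)&(\frac92,5)\\ \hline
H^2\geq&\frac6{25}&\frac4{25}&\frac{10}{49}&\frac8{27}
\end{array}
\end{equation}
We also write $S$ for its images on $Y$ and $F_0$, so that $H^2=K^2S$ and $\rho_m=P_m-h^0(mK-S)$. By \eqref{cong}, either $D$ is prime, or $r$ is odd and $D=D_1+D_2$ with $K^2D_i=\frac1{2r}$, where the primes $D_1,D_2$ may coincide. The fixed part $Z$ of $|3K|$ on $F_0$ satisfies $Z\leq3D$, and $Z\not\geq D$ because $P_2=1$. This leaves three cases.

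\emph{Case 1: $Z=0$, or $Z=D_1\neq D_2$.} Then $H^0(5K-S)=H^0(2K+Z)$ is a proper subspace of $H^0(3K)$. So $\rho_5=5$ and $3V\geq H^2\geq\frac6{25}$, a contradiction.

\emph{Case 2: $D=2D_1$ and $Z=D_1$.} Then $S\sim5D_1$ and $H^2\leq\frac5{26}$. The restrictions of $H^0(14D_1)$ and $H^0(9D_1)$ to $S$ have dimensions adding up to $P_7-P_2=11$. So the first is at least $7$ or the second is at least $5$. Both contradict \eqref{tab}.

\emph{Case 3: $D_1\neq D_2$, and $Z=2D_1$ or $3D_1$.} On $Y$ we have $0\leq KS^2\leq r(K^2S)^2$, by mobility and the Hodge index theorem.

If $Z=3D_1$, then $K^2S=\frac3{2r}$. By \eqref{cong}, $S$ has type $i=\frac{r+3}2$ at $(1,r)$ and is nontrivial at exactly one of the points $(1,2)$. Hence $KS^2\equiv\frac9{4r}+\frac r4\pmod1$. This forces $KS^2\leq\frac9{4r}-\frac14<0$, which is absurd.

If $Z=2D_1$, then $H^2=\frac2r\leq\frac2{13}$. In the same way $KS^2\equiv\frac4r\pmod 1$, so $KS^2=\frac4r$. By \eqref{tab}, $\rho_5\leq3$. For $m=5$ all $a_i$ are at most $2$, since $K^2(5K-3S)<0$. So at least two of them are positive. Thus $|5K-S|$ induces on $S$ a pencil of curves $C$ with $\xi\leq KS(5K-S)=\frac6r<\frac12$. Again the $4$-canonical map contracts $C$. Moreover $\rho_4=4-h^0(K+2D_1)=3$, because $H^0(K+2D_1)$ is a proper subspace of $H^0(3K)$. Hence (b) applies with $\beta=\frac12$ and gives $H^2\geq\frac16$, a contradiction.
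\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
In each of the three baskets the indices are pairwise coprime, and their product is $I=1/V$. The basket of a non-Gorenstein terminal point which is not a cyclic quotient contains two entries with non-coprime indices \cite{Re}. So the non-Gorenstein points of $Y$ are exactly the quotient points in the basket.

\begin{claim}\label{local}
The morphism $Y\to F_0$ is an isomorphism near the quotient points. The divisor $D$ is prime. Every curve $\gamma$ in the singular locus of $F_0$ has $K\cdot\gamma\in\bZ$.
\end{claim}

\begin{proof}
By \eqref{cong}, every prime divisor $T$ on $F_0$ has $K^2T\geq1/I$, so $D$ is prime. If $E$ is a Weil divisor on $Y$ with $K^2E=0$, then all its local types $i$ vanish by \eqref{cong} and coprimality. Hence $KE^2$ is even. Take for $E$ the divisor over $\gamma$ which cuts out the fundamental cycle on a general transverse surface. Then $KE^2=-2K\cdot\gamma$, so $K\cdot\gamma\in\bZ$.

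Next consider a crepant model of $F_0$ whose non-Gorenstein points are these quotient points. On it, a smooth curve $C$ with $K\cdot C=0$ passes through none of them. Indeed, by coprimality, the local contribution to $K\cdot C$ at such a point $p$ would be an integer. So each orbifold coordinate would vanish to order at least $1$ on $C$. The maximal ideal of $p$ is generated by monomials of degree at least $2$, so $C$ would be singular.

If a crepant contraction has fibers of dimension at most $1$, then the contracted curves are smooth and rational. Thus such contractions, and in particular flops, are isomorphisms near the quotient points.

Let $E\subset Y$ be a prime divisor which is exceptional over $F_0$. After flops, $E$ is contracted by an extremal crepant contraction $h$. If $h(E)$ is a curve, then $E$ misses the quotient points by the above. If $h(E)$ is a point, then by relative vanishing the length of $h_*\cO(mK)/h_*\cO(mK-E)$ equals $\chi(mK)-\chi(mK-E)$. By Reid's formula this is independent of $m$, because $K^2E=KE^2=0$ and the local types of $E$ vanish. The length is $1$ for $m=0$, and it would be $0$ for $m=1$ if $K$ were not Cartier at $h(E)$. So again $E$ misses the quotient points.

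Finally, a minimal model program over $F_0$ contracts all exceptional divisors and ends with a small morphism to $F_0$. None of these steps affects the quotient points.
\end{proof}

We now count sections of multiplier ideals. The idea comes from Koll\'ar's appendix to \cite{CCJ}. For $m\geq2$ and rational $0<c<1$, let $\mathcal J_m^c\subset\cO_{F_0}(mK)$ be the sheaf of local sections $u$ such that
$$v(u)+A(v)>c\,v(D)\quad\text{for all }v,$$
and let $\cQ_m^c$ be the quotient. On a log resolution $\pi\colon W\to F_0$ one has $\mathcal J_m^c=\pi_*\cO_W(K_W+\lceil(m-1-c)\pi^*D\rceil)$. So neither $\mathcal J_m^c$ nor $\cO(mK)$ has higher cohomology. Moreover $\mathcal J_m^c\supset\cO(mK-D)$. Hence
\begin{equation}\label{Q}
H^1(\cQ_m^c)=0,\qquad h^0(\cQ_m^c)\leq P_m-P_{m-1}.
\end{equation}
In particular $H^0(\cQ_2^c)=0$ and $h^0(\cQ^c_3)\leq1$.

The support of $\cQ_m^c$ has dimension at most $1$, as $D$ is reduced. Let $e_\gamma$ be its length at the generic point of a curve $\gamma$, for $c$ close to $1$, and put $j_\gamma=IK\cdot\gamma\in\bZ_{>0}$. Since $IK$ is Cartier, \eqref{Q} and \eqref{RR} give
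\begin{equation}\label{count}
\sum_\gamma e_\gamma j_\gamma=\chi(\cQ^c_{I+2})-\chi(\cQ_2^c)\leq P_{I+2}-P_{I+1}=\begin{cases}9&\text{if }I=14,\\12&\text{if }I=20.\end{cases}
\end{equation}
Let $c_1\leq1$ be the largest number such that $(F_0,c_1D)$ is lc outside a finite set.

\begin{claim}\label{curves}
If $I=14$, then $c_1\geq\frac14$. If $I=20$, then $c_1\geq\frac25$.
\end{claim}

\begin{proof}
We may assume that $c_1<1$ is the threshold at the generic point of a curve $\gamma$. By \eqref{count}, $j_\gamma<I$. So $F_0$ is smooth at a general point of $\gamma$, by Claim \ref{local}. On a general transverse surface the threshold is computed by a monomial valuation $v$ in suitable coordinates \cite{Kwk}. Let its weights be $(1,\lambda)$ with $\lambda\geq1$. Then $v(D)=(1+\lambda)/c_1$, and
$$e_\gamma\geq\#\{(a,b)\in\bZ_{>0}^2\mid a+b\lambda<v(D)\}.$$
If $c_1<\frac14$, this gives $e_\gamma\geq16$, contradicting \eqref{count}.

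Suppose that $I=20$ and $c_1<\frac25$. For $1\leq a,b\leq4$, at least one of $(a,b)$ and $(5-a,5-b)$ is counted. So $e_\gamma\geq8$ and $j_\gamma=1$. Take $S\in|3K|$ different from $3D$; it does not contain $D$. It contains $\gamma$, for otherwise $S\cdot\gamma=\frac3{20}$ would be a sum of non-negative integer multiples of $\frac14$ and $\frac15$. From $K\cdot D\cdot S=\frac3{20}$ we get $\mult_\gamma D\leq3$. Thus $\frac52(1+\lambda)<v(D)\leq3\lambda$, and $\lambda>5$. Now the pairs $(a,1)$ with $a\leq10$ and $(a,2)$ with $a\leq5$ are all counted. So $e_\gamma\geq15$, contradicting \eqref{count}.
\end{proof}

For $c<c_1$ the sheaf $\cQ_2^c$ has finite support, so it is zero. Suppose that $v$ satisfies $\tau:=c_1v(D)-A(v)>0$. Its center is a point $p$, and
\begin{equation}\label{pt}
v(u)\geq\tau\quad\text{for every local section $u$ of $2K$ at }p.
\end{equation}
In particular $p$ is a quotient point of index at least $3$. Lift $v$ to the orbifold chart, and write $u_i$ for an eigencoordinate which is a local section of $iK$. Recall that $A(v)$ is at least the sum of the values of $v$ on the three coordinates.
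\begin{itemize}
\item At $(2,7)$ the coordinates are $u_3,u_4,u_6$. Applying \eqref{pt} to $u_3u_6$ gives $A(v)\geq\tau$.
\item At $(2,5)$ they are $u_2,u_3,u_4$. Applying \eqref{pt} to $u_2$ and $u_3u_4$ gives $A(v)\geq2\tau$.
\item At $(1,4)$ they are $u_1,u_3,u_3'$, and each has value at least $\tau/2$. For $c<c_1$ the sheaf $\cQ_3^c$ has length at most $1$. So after a linear change of $u_3,u_3'$ we have $v(u_3)\geq\tau$. Again $A(v)\geq2\tau$.
\end{itemize}
Hence $\lct(F_0;D)\geq\frac12c_1$ if $I=14$, and $\lct(F_0;D)\geq\frac23c_1$ if $I=20$. With Claim \ref{curves}, this proves (1) and (2).

We turn to (3). Here $F_0=\{w^2=G(x,y,z,t)\}$ and $D=\{x=0\}$. Put $G_0=G(0,y,z,t)$, and let $p_y,p_z,p_t$ be the coordinate points. By Claim \ref{local}, $F_0$ has no point of index $4$ and is quasi-smooth at $p_t$ and $p_y$. So $G$ contains $z^7$, $t^5y$, and at least one of $y^8z$ and $y^9x$.

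A repeated factor of $G_0$ could vanish neither at $p_z$ nor at $p_t$. Its degree would be divisible by $20$, which is impossible. Thus $D$ is normal and $c_1=1$. Since $D$ is quasi-smooth at $p_t$, \eqref{pt} shows that $(F_0,D)$ is lc away from $p_y$. If $\lct(F_0;D)\geq\frac{41}{46}$, then \eqref{nulct} gives $\nu(F_0,D)\geq\frac7{87}>\frac{3113}{38700}$. So assume that the threshold at $p_y$ is less than $\frac{41}{46}$.

Then $y^8z$ does not occur in $G$, and $z,t,w$ are orbifold coordinates at $p_y$. In them $D$ is given by $w^2=g(z,t)$, where $g=G_0(1,z,t)$ is a combination of
$$z^7,\ t^5,\ t^2,\ z^2t,\ z^4,\ zt^3,\ z^3t^2,\ z^5t,\ z^2t^4$$
in which the first two terms occur. We have $\lct(w^2-g)=\min\{1,\frac12+\lct(g)\}$, so $\lct(g)<\frac9{23}$. Also $\lct(g)$ is at least the threshold of any weighted initial form of $g$; see \cite[Section 8]{Ko} for both facts. In particular $t^2$ and $z^2t$ do not occur.

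We check that $g$ is nondegenerate with respect to its Newton polygon. The only possible edge with more than two terms is the one through $z^7,z^5t,z^3t^2,zt^3$. If it is degenerate, then $z^4$ does not occur. Putting $u=t-\theta z^2$ for a suitable $\theta\neq0$, we can write
$$g=zu^2(\alpha u+\beta z^2)+(u+\theta z^2)^4(\kappa u+\epsilon z^2),\qquad\kappa\neq0,\quad(\alpha,\beta)\neq(0,0).$$
Up to nonzero coefficients, the initial forms are as follows.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
 &\text{weights of }(z,u)&\text{initial form}&\text{its threshold}\\ \hline
\alpha\beta\neq0&(1,2)&zu^2(u+z^2)&3/7\\
\alpha=0&(1,1)&u^2(z^3+u^3)&2/5\\
\beta=0,\ \epsilon\neq0&(1,3)&zu^3+z^{10}&2/5\\
\beta=\epsilon=0&(2,7)&zu^3+z^8u&9/23
\end{array}
$$
Each row contradicts $\lct(g)<\frac9{23}$. So $g$, and hence $w^2-g$, is nondegenerate.

We claim that every divisorial valuation $v$ satisfies
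\begin{equation}\label{ineq}
\begin{gathered}
70A(v)\geq59v(D),\qquad 90A(v)+43v(z)\geq82v(D),\\
112A(v)+43v(t)\geq103v(D).
\end{gathered}
\end{equation}
This is clear if the center of $v$ is not $p_y$, since then $A(v)\geq v(D)$. Near $p_y$, each inequality says that a certain sub-pair is lc. Its boundary consists of $D$, with coefficient less than $1$, and a multiple of a coordinate plane. By nondegeneracy it has a toric log resolution, so it suffices to check monomial valuations. For these,
$$A(v)=v(z)+v(t)+v(w),\qquad v(D)\leq\min\{7v(z),5v(t),2v(w)\},$$
and \eqref{ineq} follows.

By \eqref{ineq}, the functions $\bar y=y/x^3$, $\bar z=z/x^4$ and $\bar t=t/x^5$ have pole order along $v$ at most $\frac{70}{43}$, $\frac{90}{43}$ and $\frac{112}{43}$ times $A(v)+v(D)$, respectively. Put $\Lambda(a,b,c)=(70a+90b+112c)/43$. Then $R_m^s$ contains the linearly independent functions $\bar y^a\bar z^b\bar t^c$ and $\bar y^a\bar z^b\bar t^c\,w/x^{14}$ for all non-negative integers $a,b,c$ with
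$$3a+4b+5c\leq m-14,\qquad\Lambda(a,b,c)\leq ms-14.$$
Hence $30\psi(s)$ is at least the proportion of the simplex $\{a,b,c\geq0,\ 3a+4b+5c\leq1\}$ on which $\Lambda\leq s$. At the four vertices $\Lambda$ takes the values $0,\frac{70}{129},\frac{45}{86},\frac{112}{215}$. Integrating over $s$, we conclude that
$$\nu(F_0,D)\geq\frac1{30}\Big(4-\frac{70}{129}-\frac{45}{86}-\frac{112}{215}\Big)=\frac{3113}{38700}.\qedhere$$
\end{proof}

\end{document}
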